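\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title[Null-homologous sets of Reeb orbits]{On the existence of null-homologous sets of Reeb orbits in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{strong Weinstein conjecture, Reeb vector field, embedded contact homology, asymptotic cycle, Birkhoff section}

\begin{abstract}
The strong Weinstein conjecture predicts that every Reeb vector field on a closed manifold has periodic orbits whose sum, with positive multiplicities, is null-homologous. We prove it for every contact form on every closed $3$-manifold that does not fiber over the circle. On an arbitrary closed $3$-manifold, we prove it for an open and dense set of contact forms. Generically, every periodic orbit takes part in such a sum.
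\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Taubes' solution of the Weinstein conjecture \cite{Ta1}, a Reeb vector field on a closed $3$-manifold $M$ always has a periodic orbit. The flow also preserves the contact volume, and the average homology class of the trajectories for this volume is zero, because $d\lambda$ is exact. Can this cancellation be seen on periodic orbits alone? The \emph{strong Weinstein conjecture} of Abbas, Cieliebak and Hofer \cite{ACH} says that it can: there should be periodic orbits $\gamma_1,\dots,\gamma_r$, with $r\geq1$, and positive integers $m_i$ such that
\[
m_1[\gamma_1]+\dots+m_r[\gamma_r]=0\quad\text{in }H_1(M;\Z).
\]
We call such a sum a \emph{null-homologous orbit set}.

The conjecture was established in \cite{ACH} for planar contact structures. When the contact structure $\xi$ is overtwisted, or when $\pi_2(M)\neq0$, Hofer \cite{Ho} finds a contractible orbit. Taubes' theorem gives orbit sets in every class $\Gamma$ for which $c_1(\xi)+2\,\mathrm{PD}(\Gamma)$ is torsion, and this settles the case where $c_1(\xi)$ is torsion. It is also well known that the conjecture holds when the contact invariant in embedded contact homology (ECH) vanishes. The general case is listed as open in Hutchings' recent survey \cite{Hu4}.

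Our first result makes no assumption on the contact form.

\begin{thm}\label{thm: fibered}
If a closed connected $3$-manifold $M$ does not fiber over the circle, then every contact form on $M$ has a null-homologous orbit set. More precisely, if a contact form defining $\xi$ has none, then $M$ fibers over the circle, with a connected fiber $F$ of genus $g\geq2$ such that $|\langle c_1(\xi),[F]\rangle|=2g-2$.
\end{thm}

The exceptional contact structures do exist, for instance the perturbations of a fibration constructed by Eliashberg and Thurston \cite{ET}. For them the Floer group of the zero class has rank one and the empty set accounts for it, so the orbits have to be found in another way. Our second result covers every contact structure.

\begin{thm}\label{thm: generic}
Let $\xi$ be a cooriented contact structure on a closed connected $3$-manifold. For a $C^\infty$-generic contact form defining $\xi$, every periodic orbit belongs to a null-homologous orbit set. The strong Weinstein conjecture holds on a $C^2$-open and $C^\infty$-dense set of contact forms defining $\xi$.
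\end{thm}

A contact form is \emph{strongly nondegenerate} if its periodic orbits and their iterates are nondegenerate, and the stable and unstable manifolds of its hyperbolic orbits intersect transversely. On many fibered manifolds this explicit hypothesis is enough.

\begin{thm}\label{thm: bone}
If $b_1(M)=1$ and $M$ is not a graph manifold, then every strongly nondegenerate contact form on $M$ has a null-homologous orbit set.
\end{thm}

We do not prove the conjecture in full. It remains open for non-generic forms defining the exceptional contact structures of Theorem~\ref{thm: fibered}.

\medskip

Theorems~\ref{thm: generic} and~\ref{thm: bone} rest on an idea of Colin, Dehornoy and Rechtman \cite{CDR}. The $U$-map of ECH provides a holomorphic curve through any prescribed point, even a point of a periodic orbit. These curves project to surfaces that the flow crosses positively, and such surfaces can be added to one another. In \cite{CDR} the points are spread over the whole manifold, and the sum is completed into a broken book decomposition. Here we choose the same point $k$ times, on a periodic orbit $\eta$. Fix a class $\Gamma$ as in Taubes' theorem. If $\eta$ belongs to no orbit set of class $\Gamma$, then the sum crosses $\eta$ at least $k$ times, although its boundary has action $O(\sqrt k)$. We show that this cannot happen when $[\eta]$ occurs in a positive decomposition of the asymptotic cycle of an invariant set (Proposition~\ref{prop: key}). Then $[\eta]$ can be subtracted from $\Gamma$ without leaving the cone spanned by the periodic orbits. The bookkeeping of intersections is a variant of Hutchings' knot filtration \cite{Hu3}.

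The invariant sets are found near horseshoes, by a bounded deviation argument. It is modelled on the proofs of Boyland's conjecture on rotation sets of torus maps by Addas-Zanata \cite{AZ} and by Le Calvez and Tal \cite{LT}. It takes place on a Birkhoff section. The sections and the horseshoes come from the theory of broken books \cite{CDR,CM,CHR}.

Theorem~\ref{thm: fibered} is independent of Proposition~\ref{prop: key}. Its proof shows that a counterexample has extremal Floer homology of rank one in every finite cover. That such a condition characterizes fibrations is an idea of Ghiggini and Ni (see \cite{Ni1}), and we use it through a theorem of Friedl and Vidussi \cite{FV}. The closest earlier use of this principle in dynamics that we know is the work of Hutchings and Taubes on stable Hamiltonian structures \cite{HT1}, in which torus bundles are the exception.

\medskip

Section~\ref{sec: def} fixes the vocabulary. Section~\ref{sec: ech} recalls what we need from ECH and proves Proposition~\ref{prop: key}. The applications are in Section~\ref{sec: app}. Theorem~\ref{thm: fibered} is proved in Section~\ref{ssec: fibered}, horseshoes are studied in Sections~\ref{ssec: closing} and~\ref{ssec: cycle}, and Theorems~\ref{thm: generic} and~\ref{thm: bone} are proved in Section~\ref{ssec: proofs}.

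\section{Orbit sets and asymptotic cycles}\label{sec: def}

Throughout, $M$ is a closed connected $3$-manifold and $\lambda$ is a smooth contact form, with Reeb vector field $R$ and kernel $\xi$. We orient $M$ by $\lambda\wedge d\lambda$ and denote by $e\in H_1(M;\Z)$ the Poincar\'e dual of $c_1(\xi)$.

\subsection{Orbit sets}

\begin{defn}
An \emph{orbit set} is a finite, possibly empty, formal sum $\alpha=\sum m_i\gamma_i$ of distinct simple periodic orbits with positive integer coefficients. Its \emph{class} is $[\alpha]=\sum m_i[\gamma_i]\in H_1(M;\Z)$ and its \emph{action} is $\A(\alpha)=\sum m_i\int_{\gamma_i}\lambda$. It is \emph{null-homologous} if it is nonempty and $[\alpha]=0$.
\end{defn}

We denote by $\cP\subset H_1(M;\R)$ the convex cone of finite nonnegative combinations of classes of periodic orbits. Real coefficients are enough for our problem:

\begin{lemma}\label{lemma: rational}
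Suppose that $\sum_{i=1}^r c_i[\gamma_i]=0$ in $H_1(M;\R)$, where $r\geq1$, the $\gamma_i$ are periodic orbits and all $c_i>0$. Then there is a null-homologous orbit set made of the $\gamma_i$.
\end{lemma}

\begin{proof}
The relation is a linear system with integer coefficients, so its rational solutions are dense among its real ones. Take a positive rational solution, clear the denominators, and multiply by the order of the torsion subgroup of $H_1(M;\Z)$.
\end{proof}

We shall also use a standard consequence of the Arzel\`a--Ascoli theorem. Suppose that $\lambda_n\to\lambda$ smoothly and that $\lambda_n$ has a nonempty orbit set of class $\Gamma$, with action bounded independently of $n$. Then $\lambda$ has a nonempty orbit set of class $\Gamma$.

\subsection{Asymptotic cycles}

Let $W\subset M$ be a Borel set invariant under the flow. For every function $f$ we have $\int_W df\wedge d\lambda=\int_W df(R)\,\lambda\wedge d\lambda=0$. Thus the bounded $2$-form $\mathbf 1_W\,d\lambda$ is closed in the sense of currents.

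\begin{defn}[after Schwartzman \cite{Sc}]
The \emph{asymptotic cycle} $\rho(W)\in H_1(M;\R)$ is the Poincar\'e dual of the class of $\mathbf 1_W\,d\lambda$. Its pairing with a closed $1$-form $\beta$ is $\int_W\beta(R)\,\lambda\wedge d\lambda$.
\end{defn}

\section{Construction of orbit sets from ECH theory}\label{sec: ech}

The goal of this section is the following statement. Since $TM$ is trivial, $e$ is divisible by two, so a class $\Gamma$ as below always exists.

\begin{prop}\label{prop: key}
Let $\lambda$ be nondegenerate and let $\Gamma\in H_1(M;\Z)$ be such that $e+2\Gamma$ is torsion. Suppose that an invariant Borel set $W$ satisfies
\[
\rho(W)=c_0[\eta_0]+\dots+c_r[\eta_r],
\]
where the $\eta_j$ are simple periodic orbits and all $c_j>0$. Then $\eta_0$ belongs to an orbit set of class $\Gamma$.
\end{prop}

\subsection{Embedded contact homology}\label{ssec: ech}

Our reference is \cite{Hu2}, and all Floer homologies have coefficients in $\Z/2$. Let $\lambda$ be nondegenerate and let $J$ be a generic adapted almost complex structure on $\R\times M$. A \emph{holomorphic current from $\alpha$ to $\beta$} is a finite sum of $J$-holomorphic curves with positive multiplicities, whose positive ends add up to the orbit set $\alpha$ and whose negative ends add up to $\beta$. The form $d\lambda$ is nonnegative on it, with integral $\A(\alpha)-\A(\beta)$.

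The ECH complex in the class $\Gamma$ is generated by some of the orbit sets of class $\Gamma$. The generators of action less than $L$ span a subcomplex, with homology $ECH^L(\lambda,\Gamma)$. The empty set is a cycle in the class $0$. We use four facts.

\begin{enumerate}
\item[(E1)] The homology $ECH(M,\xi,\Gamma)$ of the whole complex does not depend on $\lambda$. It is isomorphic to $HF^+(-M,\mathfrak s_\Gamma)$, where $\mathfrak s_\Gamma=\mathfrak s_\xi+\mathrm{PD}(\Gamma)$ has first Chern class dual to $e+2\Gamma$ \cite{Ta2,KLT,CGH}.
\item[(E2)] Let $\lambda_+=e^f\lambda_-$ with $f>0$, both forms being nondegenerate. There are maps $ECH^L(\lambda_+,\Gamma)\to ECH^L(\lambda_-,\Gamma)$, compatible with increasing $L$, whose direct limit is the identity of $ECH(M,\xi,\Gamma)$. For $\Gamma=0$ they send $[\emptyset]$ to $[\emptyset]$ \cite{HT2,Hu1}.
\item[(E3)] For generic $z\in M$, a count of holomorphic currents passing through $(0,z)$ defines a chain map $U_z$. The induced map $U$ on homology does not depend on $z$ \cite[Section 3.8]{Hu2}.
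\item[(E4)] If $e+2\Gamma$ is torsion, there are nonzero classes $\sigma_0,\sigma_1,\dots$ of distinct degrees in $ECH(M,\xi,\Gamma)$ with $U\sigma_{k+1}=\sigma_k$. Moreover $\sigma_k$ is represented by a sum of generators of action at most $L_k$, where $L_k=O(\sqrt k)$ \cite{CH,CHRa}.
\end{enumerate}

For the rest of this section, $\lambda$, $J$ and $\Gamma$ are fixed as in Proposition~\ref{prop: key}.

\subsection{Curves through a point of a periodic orbit}

The next lemma iterates the construction of \cite[Lemma 3.1]{CDR}.

\begin{lemma}\label{lemma: chain}
Let $\eta$ be a simple periodic orbit that belongs to no orbit set of class $\Gamma$. For every $k$ there are orbit sets $\alpha_k,\dots,\alpha_0$ of class $\Gamma$, with $\A(\alpha_k)\leq L_k$, and holomorphic currents $C_i$ from $\alpha_i$ to $\alpha_{i-1}$, for $1\leq i\leq k$, each of which intersects $\R\times\eta$.
\end{lemma}

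\begin{proof}
Fix $k$ and a point $z\in\eta$. We claim that the following holds for $z'$ close enough to $z$: every holomorphic current that passes through $(0,z')$, and joins orbit sets of class $\Gamma$ and action at most $L_k$, intersects $\R\times\eta$.

Otherwise there are such currents, disjoint from $\R\times\eta$, passing through points that converge to $(0,z)$. By Gromov compactness for currents \cite[Section 5.3]{Hu2}, a subsequence converges on compact sets, as currents and as point sets, to a holomorphic current $C$ between orbit sets of class $\Gamma$. By the hypothesis on $\eta$, the cylinder $\R\times\eta$ is not a component of $C$. Hence $(0,z)$ is an isolated intersection point of $C$ and $\R\times\eta$. Its local intersection number is positive, so the approximating currents also intersect $\R\times\eta$. This contradiction proves the claim.

Now choose a generic $z'$ as in the claim, and a cycle $x$ representing $\sigma_k$ as in (E4). The chain $U_{z'}^kx$ represents $\sigma_0$, so it is nonzero. A nonzero term in its expansion gives the $\alpha_i$ and the $C_i$.
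\end{proof}

\subsection{Counting intersections}

We integrate forms on $M$ over holomorphic currents by pulling them back to $\R\times M$. The ends converge exponentially fast to periodic orbits, so the projections to $M$ have finite area and Stokes' theorem applies.

Let $\eta$ be a simple periodic orbit. Identify a tubular neighborhood of $\eta$ with $\eta\times D^2$, and let $(r,\vartheta)$ be positively oriented polar coordinates on $D^2$, with $\vartheta\in\R/\Z$. Let $\chi(r)$ be equal to $1$ near $r=0$ and to $0$ near $r=1$. The form $\nu=\chi(r)\,d\vartheta$ is smooth on $M\setminus\eta$. The form $\theta_\eta=-d\nu$ extends smoothly to $M$, where it is closed and Poincar\'e dual to $\eta$.

For a simple periodic orbit $\gamma\neq\eta$, set $\ell_\eta(\gamma)=\int_\gamma\nu$. Let $\ell_\eta(\eta)$ be the rotation number of the linearized flow along $\eta$ in the chosen trivialization. Extend $\ell_\eta$ linearly to orbit sets. The $D^2$-component of $R$ is $O(r)$, so $\nu(R)$ is bounded. Hence there is a constant $D_\eta$ such that
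\begin{equation}\label{eq: ell}
|\ell_\eta(\alpha)|\leq D_\eta\,\A(\alpha)\quad\text{for every orbit set }\alpha.
\end{equation}

For a holomorphic current $C$, let $I_\eta(C)\geq0$ be the intersection number of $\R\times\eta$ with the components of $C$ other than $\R\times\eta$.

\begin{lemma}\label{lemma: linking}
If $C$ is a holomorphic current from $\alpha$ to $\beta$, then
\[
I_\eta(C)\leq\int_C\theta_\eta+\ell_\eta(\alpha)-\ell_\eta(\beta).
\]
\end{lemma}

\begin{proof}
Both sides are additive, and both vanish on trivial cylinders. So we may assume that $C$ is a single nontrivial curve. By the asymptotic analysis of \cite{HWZ}, recalled in \cite[Section 5.1]{Hu2}, an end of $C$ that covers $\eta$ with multiplicity $q$ is eventually disjoint from $\R\times\eta$. Its winding number around $\eta$ is at most $\lfloor q\,\ell_\eta(\eta)\rfloor$ if the end is positive, and at least $\lceil q\,\ell_\eta(\eta)\rceil$ if it is negative.

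Truncate the ends of $C$, remove small discs around its intersections with $\R\times\eta$, and apply Stokes' theorem to $\nu$. In the limit, we find that $I_\eta(C)$ is equal to $\int_C\theta_\eta$, plus the integrals of $\nu$ around the positive ends, minus those around the negative ends. For an end covering $\gamma\neq\eta$ with multiplicity $q$, this integral is $q\,\ell_\eta(\gamma)$. For an end covering $\eta$ it is the winding number, and the bounds above give the inequality.
\end{proof}

The term $\int_C\theta_\eta$ depends on the relative homology class of $C$, which the action does not control in general. The invariant set $W$ provides this control.

\begin{lemma}\label{lemma: flux}
Let $W$ be an invariant Borel set, and let $\theta$ be a smooth closed $2$-form Poincar\'e dual to $\rho(W)$. There is a constant $D$ such that, for every $k$ and all holomorphic currents $C_i$ from $\alpha_i$ to $\alpha_{i-1}$, $1\leq i\leq k$,
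\[
\sum_{i=1}^k\int_{C_i}\theta\leq D\,\A(\alpha_k).
\]
\end{lemma}

\begin{proof}
We regularize $\mathbf 1_W\,d\lambda$. Take a smooth family $(g_v)_{v\in\R^N}$ of diffeomorphisms of $M$, with $g_0=\mathrm{id}$, such that $v\mapsto g_v(x)$ is a submersion at $0$ for every $x$. Let $\omega_\epsilon$ be the average of $g_v^*(\mathbf 1_W\,d\lambda)$ against a smooth probability density supported in $\{|v|\leq\epsilon\}$. For small $\epsilon$, the form $\omega_\epsilon$ is smooth, closed and cohomologous to $\theta$. Since $0\leq\mathbf 1_W\leq1$, we have
\[
|\omega_\epsilon(w)|\leq|d\lambda(w)|+O(\epsilon)|w|
\]
for every tangent bivector $w$. In particular the exact forms $\theta-\omega_\epsilon$ are uniformly bounded. By Hodge theory and the $L^p$ elliptic estimate for some $p>3$, they have primitives $\beta_\epsilon$ with $|\beta_\epsilon(R)|\leq D_0$, where $D_0$ depends only on $\theta$ and $\lambda$.

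Let $S=\sum_iC_i$. The intermediate ends cancel, so its boundary is $\alpha_k-\alpha_0$. As $d\lambda\geq0$ on $S$ and the projection of $S$ has finite area,
\[
\int_S\theta=\int_S\omega_\epsilon+\int_{\alpha_k-\alpha_0}\beta_\epsilon
\leq\int_Sd\lambda+O(\epsilon)+D_0\big(\A(\alpha_k)+\A(\alpha_0)\big).
\]
Let $\epsilon\to0$ with $S$ fixed. Since $\int_Sd\lambda=\A(\alpha_k)-\A(\alpha_0)\geq0$, we can take $D=1+2D_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: key}]
Suppose that $\eta_0$ belongs to no orbit set of class $\Gamma$. Take the currents $C_1,\dots,C_k$ given by Lemma~\ref{lemma: chain} for $\eta_0$. None of them contains $\R\times\eta_0$, so $I_{\eta_0}(C_i)\geq1$ for all $i$. The form $\theta=\sum_jc_j\theta_{\eta_j}$ is Poincar\'e dual to $\rho(W)$. Summing the inequalities of Lemma~\ref{lemma: linking}, we get
\[
c_0k\leq\sum_{i,j}c_jI_{\eta_j}(C_i)\leq\sum_i\int_{C_i}\theta+\sum_jc_j\big(\ell_{\eta_j}(\alpha_k)-\ell_{\eta_j}(\alpha_0)\big).
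\]
By Lemma~\ref{lemma: flux} and \eqref{eq: ell}, the right-hand side is at most $(D+2\sum_jc_jD_{\eta_j})L_k$. This is $O(\sqrt k)$, a contradiction for large $k$.
\end{proof}

\section{Applications}\label{sec: app}

We first treat arbitrary contact forms, by Floer theory alone. We then use Proposition~\ref{prop: key} to treat generic forms on all manifolds.

\subsection{Theorem~\ref{thm: fibered} for arbitrary contact forms}\label{ssec: fibered}

In this subsection $\lambda$ may be degenerate. Set
\[
\Omega=\{\Gamma\in H_1(M;\Z):ECH(M,\xi,\Gamma)\neq0\}.
\]
By (E1) this set is finite. Denote by $x$ the Thurston norm on $H^1(M;\R)$. We use the following results.

\begin{enumerate}
\item[(T1)] For $\psi\in H^1(M;\mathbb Q)$ and $\Gamma\in\Omega$, one has $\psi(e+2\Gamma)\geq-x(\psi)$. If $M$ is irreducible, then for each $\psi$ equality holds for some $\Gamma\in\Omega$. Through (E1), these are the adjunction inequality \cite{OS1} and the detection of the Thurston norm by Floer homology (\cite{OS2}, and \cite[Section 41]{KM}, \cite{Ni2} for untwisted coefficients).
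\item[(T2)] If $b_1(M)\geq2$ and $\mathfrak s$ is a non-torsion $\mathrm{Spin}^c$ structure, then the Euler characteristic of $HF^+(M,\mathfrak s)$ is, up to sign, the Turaev torsion $\tau(\mathfrak s)$ \cite{OS1}.
\item[(T3)] Let $\varphi\in H^1(M;\Z)$ be nonzero, and let $\Delta_{M,\varphi}\in\Z[t^{\pm1}]$ be its Alexander polynomial. If $b_1(M)=1$, then $\Delta_{M,\varphi}\neq0$. If $b_1(M)\geq2$, then $\Delta_{M,\varphi}$ is a nonzero multiple of $\sum_\Gamma\tau(\mathfrak s_\Gamma)\,t^{\varphi(\Gamma)}$, in the sense that it is the product of this sum by a nonzero Laurent polynomial \cite{Tu}.
\item[(T4)] If a nonzero class $\varphi\in H^1(M;\Z)$ is not fibered, there is a connected finite cover $p:M'\to M$ with $\Delta_{M',p^*\varphi}=0$. This is the vanishing theorem of Friedl and Vidussi \cite{FV}; the twisted Alexander polynomial of a finite quotient is the ordinary one of the corresponding cover.
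\end{enumerate}

\begin{lemma}\label{lemma: rankone}
Every $\Gamma\in\Omega$ is the class of an orbit set of $\lambda$. If $\lambda$ has no null-homologous orbit set, then $ECH(M,\xi,0)\simeq\Z/2$.
\end{lemma}

\begin{proof}
Choose nondegenerate forms $\lambda_+>\lambda$ and $\lambda_n\to\lambda$, all defining $\xi$, with $\lambda_n<\lambda_+$. A class $\sigma\in ECH(M,\xi,\Gamma)$ comes from $ECH^L(\lambda_+,\Gamma)$ for some $L$. By (E2) it comes from $ECH^L(\lambda_n,\Gamma)$ for every $n$. If $\sigma\neq0$, each $\lambda_n$ therefore has an orbit set of class $\Gamma$ and action less than $L$, and so $\lambda$ has an orbit set of class $\Gamma$.

Suppose now that $\lambda$ has no null-homologous orbit set. For every $L$ and all large $n$, the empty set is then the only generator for $\lambda_n$ of class $0$ and action less than $L$. So $ECH^L(\lambda_n,0)\simeq\Z/2$ is generated by $[\emptyset]$. By the previous paragraph, $[\emptyset]$ generates $ECH(M,\xi,0)$. If $[\emptyset]$ vanished in this group, it would vanish in $ECH^L(\lambda_+,0)$ for some $L$. By (E2) it would then vanish in $ECH^L(\lambda_n,0)$ for all $n$, which is not the case.
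\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: fibered}]
Assume that $\lambda$ has no null-homologous orbit set. By Hofer's theorem \cite{Ho} we have $\pi_2(M)=0$, so $M$ is irreducible by the Poincar\'e conjecture.

We first select a cohomology class. Let $\Gamma_0$ be such that $e+2\Gamma_0$ is torsion. By (E4), the group $ECH(M,\xi,\Gamma_0)$ is infinite-dimensional. Lemma~\ref{lemma: rankone} then shows that $\Gamma_0\in\Omega\setminus\{0\}$, that $0\in\Omega$, and that every element of $\Omega\setminus\{0\}$ is the class of a nonempty orbit set. By Lemma~\ref{lemma: rational}, the convex hull of $\Omega\setminus\{0\}$ in $H_1(M;\R)$ does not contain $0$. Hence the set $\mathcal O$ of classes in $H^1(M;\R)$ that are positive on $\Omega\setminus\{0\}$ is a nonempty open cone. By (T1),
\begin{equation}\label{eq: norm}
x(\psi)=-\psi(e)=2\psi(\Gamma_0)>0\quad\text{for every rational }\psi\in\mathcal O.
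\end{equation}
Fix a primitive integral class $\varphi\in\mathcal O$.

Let $p:M'\to M$ be a connected cover of finite degree $d$. We mark with a prime the objects associated with $\lambda'=p^*\lambda$, and set $\varphi'=p^*\varphi$. Orbit sets of $\lambda'$ project to orbit sets of $\lambda$, so $\lambda'$ has no null-homologous orbit set either.

We claim that $0$ is the only class $\Gamma'\in\Omega'$ with $\varphi'(\Gamma')=0$. Let $\Gamma'$ be such a class and let $\psi\in\mathcal O$ be rational. Lifting surfaces shows that $x(p^*\psi)\leq d\,x(\psi)$. Moreover $p_*e'=d\,e$. So (T1) on $M'$ and \eqref{eq: norm} give
\[
d\,\psi(e)+2\psi(p_*\Gamma')=(p^*\psi)(e'+2\Gamma')\geq-d\,x(\psi)=d\,\psi(e).
\]
The linear function $\psi\mapsto\psi(p_*\Gamma')$ is thus nonnegative on the open set $\mathcal O$, and it vanishes at $\varphi\in\mathcal O$. It is therefore zero, which means that $p_*\Gamma'$ is torsion. By Lemma~\ref{lemma: rankone}, $\Gamma'$ is the class of an orbit set of $\lambda'$. This orbit set must be empty, for otherwise a multiple of its projection would be null-homologous. The claim follows.

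Suppose that $b_1(M')\geq2$. When $\varphi'(\Gamma')=0$ we have $\varphi'(e'+2\Gamma')=d\,\varphi(e)\neq0$, so $\mathfrak s_{\Gamma'}$ is non-torsion. By the claim, Lemma~\ref{lemma: rankone} and (T2), the torsion $\tau(\mathfrak s_{\Gamma'})$ is then $\pm1$ for $\Gamma'=0$ and zero otherwise. The sum in (T3) has constant coefficient $\pm1$, and $\Delta_{M',\varphi'}\neq0$. If $b_1(M')=1$, this conclusion holds automatically.

Since the cover was arbitrary, (T4) shows that $\varphi$ is fibered. Its fiber $F$ is connected because $\varphi$ is primitive. By \eqref{eq: norm}, its genus $g$ satisfies $2g-2=x(\varphi)=|\langle c_1(\xi),[F]\rangle|>0$.
\end{proof}

\subsection{Closing trajectories near a horseshoe}\label{ssec: closing}

A \emph{Birkhoff section} is a compact immersed surface $S$, bounded by periodic orbits, whose interior is embedded and transverse to $R$, and which meets every trajectory in bounded time. Its first-return map $f$ is a diffeomorphism of $\mathrm{int}(S)$ that preserves the finite area $d\lambda$. Every strongly nondegenerate Reeb flow has a Birkhoff section, by a theorem of Contreras and Mazzucchelli \cite{CM}.

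In this subsection we fix such a section, and a hyperbolic periodic orbit $h\not\subset\partial S$ that has a transverse homoclinic orbit. Choose $p\in h\cap S$, of period $q$ under $f$, and set $F=f^{2q}$. Then $p$ is a hyperbolic fixed point of $F$, with positive eigenvalues and with a transverse homoclinic point.

We recall the usual horseshoe construction \cite[Sections 6.2 and 6.5]{KH}. By the inclination lemma, arcs of $W^s(p)$ and $W^u(p)$ form a grid near the homoclinic point. So there is a closed rectangle $Q\subset\mathrm{int}(S)$, disjoint from $h$, with coordinates $(u,s)\in[-3,3]^2$, such that the vertical lines $u=0,\pm2,\pm3$ lie in $W^s(p)$ and the horizontal lines $s=0,\pm2,\pm3$ lie in $W^u(p)$. Write $\partial^vQ$ and $\partial^hQ$ for the unions of its vertical and of its horizontal sides, and set $Q_0=(-1,1)^2$. Since $Q$ is disjoint from $h$, there is an $n_0$ such that
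\begin{equation}\label{eq: sides}
f^n(\partial^vQ)\cap Q=\emptyset\quad\text{and}\quad f^n(Q)\cap\partial^hQ=\emptyset\qquad\text{for }n>n_0.
\end{equation}

The inclination lemma also gives the following, for $i,j\in\{-1,0,1\}$ and $N$ large. There is a strip of full height in $Q$, close to the line $u=2i$, that $F^N$ maps onto a strip of full width close to the line $s=2j$. Its two vertical sides are sent into the two vertical sides of $Q$. We call this map a \emph{branch of type $(i,j)$}. We use the branches in two ways.

\begin{itemize}
\item For $i,j\in\{-1,1\}$, compose a branch of type $(i,0)$ with one of type $(0,j)$. This gives an iterate $G_{ij}$ of $f$, defined on a strip $V_{ij}\subset\{|u-2i|\leq\frac12\}$ of full height, with image in $\{|s-2j|\leq\frac12\}$. The vertical sides of $V_{ij}$ go to the two vertical sides of $Q$. The trajectory from any $w\in V_{ij}$ to $G_{ij}(w)$ passes through $Q_0$. We fix these four maps once and for all.
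\item For each large $N$, the branch of type $(0,0)$ has a fixed point in $Q_0$. Let $\eta_N$ be the corresponding closed trajectory. It makes a single excursion of bounded duration away from $h$, so it is simple for large $N$. Its class is $2N[h]+c$, with $c$ independent of $N$.
\end{itemize}

When $x$ and $f^n(x)$ lie in $Q$, close up the trajectory between them by an arc in $Q$, and denote by $\kappa(x,n)\in H_1(M;\R)$ the class of this loop. It is additive under concatenation. It is also continuous in $x$ with values in a lattice, so it is constant on connected subsets of $Q\cap f^{-n}(Q)$. Let $\cQ\subset\cP$ be the convex cone generated by the periodic orbits that meet $Q_0$. We fix a norm on $H_1(M;\R)$.

\begin{lemma}\label{lemma: closing}
There is a constant $C$ such that $\kappa(x,n)$ lies within distance $C$ of $\cQ$ whenever $n\geq1$ and both $x$ and $f^n(x)$ belong to $Q_0$.
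\end{lemma}

\begin{proof}
The classes $\kappa(x,n)$ with $n\leq n_0$ are bounded, so we assume $n>n_0$ and set $g=f^n$. We look for a fixed point of one of the maps $g\circ G_{ij}$.

Follow the horizontal segment from $x$ to the right side of $Q$. By \eqref{eq: sides}, its image under $g$ leaves $Q$, and it first meets $\partial Q$ on a vertical side $\{u=3i\}$, with $i=\pm1$. Let $\delta_0$ be this image arc, from $g(x)$ up to that point. It ends with a subarc $\delta$ that crosses the rectangle $B=\{1\leq iu\leq3\}$ from one vertical side to the other. Let $K$ be the connected component of $B\cap g(Q)$ that contains $\delta$. On $K$, consider the functions
\[
\tilde u=u\circ g^{-1}\quad\text{and}\quad\tilde s=s\circ g^{-1}.
\]

We extend them to $B$. By \eqref{eq: sides}, $|\tilde u|<3$ on the compact set $K$, so $\tilde u$ has a continuous extension with $|\tilde u|<3$. Again by \eqref{eq: sides}, the frontier of $K$ in $B$ is contained in $g(\partial^hQ)$, which is the union of two disjoint compact arcs. Let $E$ be a component of $B\setminus K$. Since $K$ is connected and $B$ is a disc, the frontier of $E$ in $B$ is connected. It thus lies in one of these two arcs, and $\tilde s$ is constant on it, equal to $3$ or to $-3$. Extend $\tilde s$ to $E$ by this constant. The two arcs being a positive distance apart, the resulting function is continuous on $B$. The top side of $B$ is disjoint from $K$, so on this side $\tilde s=3j$ for some $j=\pm1$. On $\delta$ we have $\tilde s=s(x)\in(-1,1)$.

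Now put $G=G_{ij}$, and extend the functions $u_G=u\circ G$ and $s_G=s\circ G$ from $V_{ij}$ to $B$. We take $u_G$ constant, equal to $\pm3$, on each side of the strip $V_{ij}$, and we keep $|s_G-2j|\leq\frac12$ everywhere.

Let $B'$ be the topological rectangle in $B$ lying between $\delta$ and the top side. The function $\tilde u-u_G$ has opposite signs on the two vertical sides of $B'$. The function $\tilde s-s_G$ has opposite signs on $\delta$ and on the top side. By the Poincar\'e--Miranda theorem, they have a common zero $w\in B'$. Since $|\tilde s(w)|=|s_G(w)|<3$, the point $w$ belongs to $K$. Since $|u_G(w)|=|\tilde u(w)|<3$, it belongs to $V_{ij}$. Therefore $g^{-1}(w)=G(w)$.

So $w$ lies on a closed trajectory, and this trajectory meets $Q_0$. The set $K\cup\delta_0$ is connected, is contained in $Q\cap g(Q)$, and contains $w$ and $g(x)$. Hence $\kappa(g^{-1}(w),n)=\kappa(x,n)$. The class of the closed trajectory, which belongs to $\cQ$, is thus the sum of $\kappa(x,n)$ and of the class associated with $G_{ij}$. The latter takes at most four values.
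\end{proof}

\subsection{The asymptotic cycle of a horseshoe}\label{ssec: cycle}

We keep the same notation. Let $W$ be the union of the trajectories that meet $Q_0$. It is an open invariant set.

\begin{lemma}\label{lemma: interior}
The class $\rho(W)$ lies in the relative interior of $\cQ$.
\end{lemma}

\begin{proof}
Let $b\in H^1(M;\R)$ be nonnegative on $\cQ$. By the separation theorem for convex sets, it is enough to show that $b(\rho(W))\geq0$, with equality only if $b$ vanishes on $\cQ$.

Let $T:Q_0\to Q_0$ be the first-return map. It is defined almost everywhere and preserves $d\lambda$. Let $\zeta(x)$ be the value of $b$ on the class $\kappa$ of the trajectory from $x$ to $T(x)$. Up to a null set, the flow on $W$ is the suspension of $T$. A closed $1$-form representing $b$ is exact on $Q$, so the closing arcs contribute only a bounded coboundary to $\zeta$. It follows that $\zeta$ is integrable and that
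\[
b(\rho(W))=\int_{Q_0}\zeta\,d\lambda.
\]

By Lemma~\ref{lemma: closing}, the sums $\zeta_m=\zeta+\zeta\circ T+\dots+\zeta\circ T^{m-1}$ are bounded below by a constant $-C'\leq0$. Set $\zeta_0=0$ and $v=\inf_{m\geq0}\zeta_m$. Then $-C'\leq v\leq0$ and
\[
\zeta+v\circ T-v\geq0.
\]
Integrating gives $b(\rho(W))\geq0$.

If equality holds, then $\zeta=v-v\circ T$ almost everywhere, so $\zeta_m\leq C'$ almost everywhere for all $m$. Suppose that a periodic orbit $\eta$ meeting $Q_0$ satisfies $b([\eta])>0$. Choose $l$ with $l\,b([\eta])>C'$. The points of $Q_0$ close enough to $\eta$ follow it for $l$ turns and then return to $Q_0$, with class $l[\eta]$. They form a set of positive area, a contradiction.
\end{proof}

We can now combine the two halves of the argument.

\begin{prop}\label{prop: reverse}
Let $\lambda$ be a nondegenerate contact form whose Reeb flow has a Birkhoff section. If $h$ is a hyperbolic periodic orbit with a transverse homoclinic orbit, then $-[h]$ belongs to the closure $\overline{\cP}$.
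\end{prop}

\begin{proof}
Fix $\Gamma$ with $e+2\Gamma$ torsion, and suppose first that $h\not\subset\partial S$. For large $N$, the simple orbit $\eta_N$ meets $Q_0$. By Lemma~\ref{lemma: interior}, we have $\rho(W)-\epsilon[\eta_N]\in\cQ$ for some $\epsilon>0$. So $\rho(W)$ is a positive combination of periodic orbits, one of which is $\eta_N$. By Proposition~\ref{prop: key}, $\eta_N$ belongs to an orbit set of class $\Gamma$. Removing one copy of it gives
\[
\Gamma-c-2N[h]\in\cP.
\]
Dividing by $2N$ and letting $N\to\infty$, we get $-[h]\in\overline{\cP}$.

Suppose now that $h\subset\partial S$. The horseshoe created by the homoclinic orbit contains infinitely many hyperbolic orbits $h_N$, with transverse homoclinic orbits, whose classes have the form $2N[h]+c'$. All but finitely many of them lie outside $\partial S$. So $-[h_N]\in\overline{\cP}$ for large $N$, and we divide by $2N$ again.
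\end{proof}

\subsection{Theorems~\ref{thm: generic} and~\ref{thm: bone}}\label{ssec: proofs}

\begin{proof}[Proof of Theorem~\ref{thm: generic}]
A $C^\infty$-generic contact form defining $\xi$ has the following properties:
\begin{itemize}
\item it is strongly nondegenerate, and hence has a Birkhoff section \cite{CM};
\item every hyperbolic periodic orbit has a transverse homoclinic orbit, by a theorem of Colin, Hryniewicz and Rechtman \cite[Theorem 1.1]{CHR};
\item every tubular neighborhood of an elliptic periodic orbit contains a hyperbolic periodic orbit, by Zehnder's theorem \cite{Ze} (see condition (G3) in \cite{CHR}).
\end{itemize}
For such a form, Proposition~\ref{prop: reverse} gives $-[h]\in\overline{\cP}$ for every hyperbolic orbit $h$. A periodic orbit contained in a thin neighborhood of an elliptic orbit $\gamma$ is homologous to a positive multiple of $\gamma$. So $-[\gamma]\in\overline{\cP}$ for elliptic orbits too.

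The closed convex cone $\overline{\cP}$ is therefore a linear subspace. A convex set has the same relative interior as its closure, so $\cP=\overline{\cP}$. Hence, for every periodic orbit $\gamma$, the class $-[\gamma]$ is a finite nonnegative combination of periodic orbits. By Lemma~\ref{lemma: rational}, $\gamma$ belongs to a null-homologous orbit set.

Finally, consider the contact forms that have a null-homologous orbit set made of nondegenerate orbits. They form a $C^2$-open set, since nondegenerate orbits persist under $C^1$-small perturbations of the vector field. Periodic orbits exist by \cite{Ta1}, so this set contains the generic forms above, and it is $C^\infty$-dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: bone}]
The flow has a Birkhoff section by \cite{CM}, and positive topological entropy by \cite[Theorem 1.3]{CDR}. By Katok's theorem \cite{Ka}, it has a hyperbolic periodic orbit $h$ with a transverse homoclinic orbit. If $[h]=0$ in $H_1(M;\R)\simeq\R$, we apply Lemma~\ref{lemma: rational} to $h$. Otherwise, Proposition~\ref{prop: reverse} provides a periodic orbit whose class has the sign opposite to that of $[h]$, and we apply Lemma~\ref{lemma: rational} to these two orbits.
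\end{proof}

\end{document}
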